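\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\sN}{\mathsf N}
\newcommand{\tp}{^{\top}}
\newcommand{\Fr}{\mathrm F}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title{A Common Information Dichotomy for Sending Correlated Sources over Multiple Access Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the sources for which the problem of Cover, El Gamal, and Salehi, lossless transmission of two correlated sources over a multiple access channel, has a computable answer. Fix any finite source with rational probabilities. If its exact common information equals its mutual information, then the optimal rate is given by the single-letter formula of Slepian and Wolf. We prove that for every other source, including the doubly symmetric binary source, no algorithm can approximate the optimal rate from a description of the channel, even within a fixed additive constant. In particular, none of these sources admits a computable single-letter characterization.
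\end{abstract}

\section{Introduction}

\subsection{Common information}

Let $(S,T)$ be a pair of finite random variables with distribution $\pi$. Join $s$ to $t$ whenever $\pi(s,t)>0$, and let $K$ be the connected component of this bipartite graph that contains $S$ and $T$. The variable $K$ is the \emph{common part} of G\'acs, K\"orner, and Witsenhausen \cite{GK,Wit}. The source is \emph{indecomposable} if $K$ is constant.

Two other notions measure the common randomness from which separate terminals can generate copies of $(S,T)$. For approximate generation, Wyner \cite{Wyner} showed that the required rate is $C_{\rm Wyner}(\pi)=\min_{S-W-T}I(S,T;W)$. Kumar, Li, and El Gamal \cite{KLE} defined the corresponding rate $C_{\rm Exact}(\pi)$ for exact generation. These quantities satisfy
\begin{equation}
H(K)\le I(S;T)\le C_{\rm Wyner}(\pi)\le C_{\rm Exact}(\pi).\label{eq:chain}
\end{equation}
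Yu and Tan \cite{YuTan} gave a multi-letter expression for $C_{\rm Exact}$, and Yu \cite{Yu} recently proved that it is additive. Every term of \eqref{eq:chain} therefore has a single-letter formula.

The sources for which \eqref{eq:chain} collapses are well understood (cf.\ \cite{AK}):
\begin{equation}
C_{\rm Exact}(\pi)=I(S;T)\quad\Longleftrightarrow\quad S-K-T.\label{eq:collapse}
\end{equation}
Indeed, if $S-K-T$, then $K$ generates the source exactly, so $C_{\rm Exact}(\pi)\le H(K)$. Conversely, the chain $S-W-T$ gives $I(S,T;W)=I(S;T)+I(S;W|T)+I(T;W|S)$. If $C_{\rm Wyner}(\pi)=I(S;T)$, an optimal $P_{W|ST}$ is thus constant on each component, which forces $S-K-T$.

In the generation problems above, both terminals start from the same random variable. We ask whether single-letter answers survive when the terminals start from the two halves of a correlated source instead. The classical coding problem in which this happens is the following.

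\subsection{Correlated sources over a multiple access channel}

A discrete memoryless multiple access channel (MAC) $\sN=P_{O|A_1A_2}$ has two finite inputs and a finite output. A $(k,n)$ code consists of encoders $S^k\mapsto A_1^n$ and $T^k\mapsto A_2^n$, and a decoder that estimates $(S^k,T^k)\sim\pi^{\otimes k}$ from $O^n$.

\begin{defn}
A rate $r$ is achievable if there are $(k_n,n)$ codes with $\liminf_n k_n/n\ge r$ and error probability tending to zero. The supremum of the achievable rates is denoted by $R^*(\pi,\sN)$.
\end{defn}

Slepian and Wolf \cite{SW} solved this problem in 1973 for senders holding one common and two private messages. Cover, El Gamal, and Salehi \cite{CES} treated arbitrary sources in 1980. They showed that separate source and channel coding is suboptimal, because correlation between the sources can be turned into useful correlation between the inputs, and they gave a single-letter sufficient condition. Dueck \cite{Dueck} showed that this condition is not necessary. Better schemes \cite{Pad} and necessary conditions \cite{KU,LW} have been found since, but the problem has remained open, even for the doubly symmetric binary source (DSBS).

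A basic demand on a solution is that it allow the optimal rate to be computed; see K\"orner \cite{Korner}. Obstructions to computability have been published for channels with memory \cite{EP,Agarwal}, for network coding with the network as part of the input \cite{Li}, and for problems involving entanglement \cite{LALS,BMZ}. None of these applies to the memoryless, classical, two-sender problem above. In the other direction, the approximate simulation of \emph{one} pair of random variables from unlimited copies of a correlated source is decidable \cite{GKS,DMN}.

\subsection{Multi-letter characterizations}

Logarithms are natural, and source symbols of probability zero are discarded. A source or channel is \emph{rational} if all its probabilities are rational.

\begin{prop}[{\cite[Theorem~1]{CES}}]\label{prop:CES}
Rate $1$ is achievable if, for some distribution $\pi_{ST}P_WP_{A_1|SW}P_{A_2|TW}\sN$,
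\begin{align*}
H(S|T)&<I(A_1;O|A_2,T,W),& H(S,T|K)&<I(A_1,A_2;O|K,W),\\
H(T|S)&<I(A_2;O|A_1,S,W),& H(S,T)&<I(A_1,A_2;O).
\end{align*}
\end{prop}

Applying this condition to blocks gives the limiting characterization of \cite{CES}. We will isolate within it a distributed synthesis problem, related to MAC resolvability \cite{Steinberg}.

Let $(U,V)\sim P$ be a finite source, and let $F$ map a finite product set $\X\times\Y$ into a Euclidean space. A \emph{synthesis code} of length $n$ is a pair of functions $U^n\mapsto X^n$ and $V^n\mapsto Y^n$. It produces
\[
Z_j=F(X_j,Y_j)+G_j,\qquad 1\le j\le n,
\]
where the $G_j$ are independent standard Gaussian vectors, independent of the source. The terminals try to make $Z^n$ look like pure noise. Writing $\gamma$ for the standard Gaussian measure in any dimension, define
\begin{equation}
\Delta(P,F):=\inf_{n\ge1}\ \min_{\text{codes}}\ \frac1nD(P_{Z^n}\|\gamma).\label{eq:Delta}
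\end{equation}
The link with transmission is the identity
\begin{equation}
I(X^n,Y^n;Z^n)=\frac12\sum_{j=1}^n\E\|F(X_j,Y_j)\|^2-D(P_{Z^n}\|\gamma).\label{eq:golden}
\end{equation}

\subsection{Main results}

Our main result says that the case settled by Slepian and Wolf is the only one with a computable answer.

\begin{thm}\label{thm:main}
Fix a rational source $\pi$ with $H(S,T)>0$.
\begin{enumerate}
\item[(a)] Suppose $C_{\rm Exact}(\pi)=I(S;T)$. Then $R^*(\pi,\sN)$ is the largest $r$ such that
\begin{equation}
\begin{aligned}
rH(S|K)&\le I(A_1;O|A_2,W),& rH(S,T|K)&\le I(A_1,A_2;O|W),\\
rH(T|K)&\le I(A_2;O|A_1,W),& rH(S,T)&\le I(A_1,A_2;O)
\end{aligned}\label{eq:SW}
\end{equation}
for some $P_WP_{A_1|W}P_{A_2|W}$ with $|\mathcal W|\le|\mathcal A_1||\mathcal A_2|+2$. In particular, it is computable from $\sN$.
\item[(b)] Suppose $C_{\rm Exact}(\pi)>I(S;T)$, and let $r_0$ be the least common denominator of the probabilities of $K$. Then the set of rational MACs with $R^*(\pi,\sN)<r_0$ is not recursively enumerable. Moreover, for every constant $c$, no algorithm approximates $R^*(\pi,\sN)$ within additive error $c$ for all rational MACs.
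\end{enumerate}
\end{thm}

Part (a) is essentially the result of \cite{SW}. Part (b) is new. The source is fixed in advance, and only the channel varies. For example, (b) holds with $r_0=1$ for every DSBS with rational crossover probability in $(0,\frac12)$. It also holds with $r_0=1$ for the uniform distribution on $\{(0,0),(0,1),(1,1)\}$, the motivating example of \cite{CES}.

\begin{rem}
Consider any formula that maximizes $r$ subject to finitely many non-strict entropy inequalities and Markov conditions, with computable coefficients and computable bounds on the number of letters and the auxiliary alphabets. By compactness, its value can be approximated effectively from above. No such formula equals $R^*(\pi,\cdot)$ in case (b). More generally, the infimum of a recursively enumerable family of computable converse bounds must fail to be tight for some channel. The channels in our proof have large alphabets, so the theorem says nothing about any particular small channel.
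\end{rem}

We derive Theorem \ref{thm:main} from the following statement about synthesis.

\begin{thm}\label{thm:synth}
Fix a rational indecomposable source $P$ that is not a product distribution. From a Turing machine $\cM$ and integers $B,q\ge2$, one can compute a map $F_{B,q}$ with algebraic values and a computable real $\theta_q>0$ such that:
\begin{enumerate}
\item[(a)] if $\cM$ halts, then $\Delta(P,F_{B,q})<\theta_q$ for all $B$ and $q$;
\item[(b)] if $\cM$ does not halt, then $\liminf_{q\to\infty}q^2\bigl(\Delta(P,F_{B,q})-\theta_q\bigr)>0$ for some $B$.
\end{enumerate}
In addition, $\max\|F_{B,q}\|^2\le c_{\cM}/q$, where $c_{\cM}$ is computable from $\cM$.
\end{thm}

The undecidability comes from the theorem of Bowen, Chapman, and Vidick \cite{BCV}, a strengthening of $\mathsf{MIP}^*=\mathsf{RE}$ \cite{MIP} that underlies the refutation of the Aldous--Lyons conjecture \cite{BCLV}. We use it as a black box. It yields equations that either have a solution in permutation matrices or have no approximate solution in orthogonal matrices.

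In the first case, the terminals simply send permuted source letters. For the second case, we show that any comparably good code produces an approximate orthogonal solution. This argument builds on three known ideas. Tensorization of maximal correlation \cite{Wit}, applied to this problem in \cite{KU}, forces the code to be nearly linear. The optimality of tight frames on Gaussian MACs \cite{RM} imposes one quadratic equation on its coefficients. A rounding lemma in the style of Friedgut, Kalai, and Naor \cite{FKN} makes the coefficients discrete, so that this one equation splits into as many as we need. Nonlocal games were used to construct MACs in \cite{LALS}, by a different mechanism.

\section{Proof of Theorem \ref{thm:synth}}

We write $\|\cdot\|_\Fr$ for the Frobenius norm and $\|\cdot\|_*$ for the sum of singular values. For a $d\times d$ matrix $h$ and square matrices $Q=(Q_1,\dots,Q_d)$ of equal size, let
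\[
h[Q]:=\sum_{a,b=1}^dh(a,b)\,Q_a\tp Q_b .
\]

\subsection{Quadratic matrix equations}

A synchronous game has finitely many questions $\omega$, answer sets $\{0,1\}^{\ell(\omega)}$, a distribution on pairs of questions, and a rule declaring which pairs of answers win. A strategy assigns to each $\omega$ orthogonal projections $(E^\omega_\alpha)_\alpha$ that sum to the identity of a common finite-dimensional Hilbert space. It answers $(\omega,\omega')$ by $(\alpha,\alpha')$ with probability equal to the normalized trace of $E^\omega_\alpha E^{\omega'}_{\alpha'}$.

\begin{prop}[{\cite[Theorem~1.1]{BCV}}]\label{prop:BCV}
From a Turing machine $\cM$ one can compute a synchronous game with the following properties. If $\cM$ does not halt, every strategy wins with probability at most $\frac12$. If $\cM$ halts, there are involutive permutation matrices $J$ and $s_{\omega,i}$, $i\le\ell(\omega)$, such that $J$ has no fixed point, the matrices $J,s_{\omega,1},\dots,s_{\omega,\ell(\omega)}$ commute for each $\omega$, and
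\begin{equation}
E^\omega_\alpha=\frac{I-J}2\prod_{i}\frac{I+(-1)^{\alpha_i}s_{\omega,i}}2\label{eq:PVM}
\end{equation}
is a strategy on the range of $I-J$ that wins with probability $1$.
\end{prop}

\begin{lem}[Quadratic equations]\label{lem:eq}
From $\cM$ one can compute $d$ and integer $d\times d$ matrices $h_1,\dots,h_t$ with the following properties.
\begin{enumerate}
\item[(i)] Each expression $Q_a\tp Q_a-Q_b\tp Q_b$ occurs among the $h_e[Q]$.
\item[(ii)] If $\cM$ halts, there are permutation matrices $Q_1,\dots,Q_d$ with pairwise disjoint supports and $h_e[Q]=0$ for all $e$.
\item[(iii)] Suppose there is a sequence of $d$-tuples of orthogonal $p\times p$ matrices, where $p$ may vary, along which $p^{-1}\|h_e[Q]\|_\Fr^2\to0$ for all $e$ and $p^{-1}\tr(Q_a\tp Q_b)\to0$ for all $a\ne b$. Then $\cM$ halts.
\end{enumerate}
\end{lem}

\begin{IEEEproof}
Regard $J$ and the $s_{\omega,i}$ as noncommuting variables. Let $\mathcal P$ consist of the polynomials
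\[
J^2-1,\qquad s_{\omega,i}^2-1,\qquad Js_{\omega,i}-s_{\omega,i}J,\qquad s_{\omega,i}s_{\omega,i'}-s_{\omega,i'}s_{\omega,i},
\]
together with
\[
(1-J)\prod_i\bigl(1+(-1)^{\alpha_i}s_{\omega,i}\bigr)\prod_i\bigl(1+(-1)^{\alpha'_i}s_{\omega',i}\bigr)
\]
for each pair $(\omega,\omega')$ of positive probability and each losing pair $(\alpha,\alpha')$. Let $\mathcal L$ be the set of words in these variables of length at most the largest degree in $\mathcal P$, including the empty word $\varnothing$.

Introduce a triple of unknown matrices $Q_{g,0},Q_{g,1},Q_{g,2}$ for each $g\in\mathcal L^2\cup\{\star\}$, and let $d$ be the total number of unknowns. Put $[g;i,j]:=Q_{g,i}\tp Q_{g,j}$ and $M_u:=[(u,\varnothing);0,1]$. Besides the equations in (i), impose
\begin{align*}
&[(u,v);0,1]=M_u,\quad[(u,v);1,2]=M_v&&(u,v\in\mathcal L),\\
&[(u,v);0,2]=[(u',v');0,2]&&(uv=u'v'\text{ as words}),\\
&\textstyle\sum_wf_wM_w=0&&(\textstyle\sum_wf_ww\in\mathcal P),\\
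&[\star;0,2]=M_J,\quad[\star;1,2]=M_\varnothing .
\end{align*}
Each equation has the form $h_e[Q]=0$.

Suppose that $\cM$ halts. Let $\sigma(w)$ be the value of the word $w$ at the matrices of Proposition \ref{prop:BCV}. A product of two orthogonal projections vanishes if its trace does, so these matrices annihilate $\mathcal P$. Let $\Pi$ be the cyclic shift of order $d$, and number the triples $0,\dots,d/3-1$. If $g$ has number $i$, set its triple equal to
\begin{align*}
&\bigl(I\otimes\Pi^{3i},\ \sigma(u)\otimes\Pi^{3i+1},\ \sigma(uv)\otimes\Pi^{3i+2}\bigr)&&\text{if }g=(u,v),\\
&\bigl(I\otimes\Pi^{3i},\ \sigma(J)\otimes\Pi^{3i},\ \sigma(J)\otimes\Pi^{3i+1}\bigr)&&\text{if }g=\star .
\end{align*}
Then $M_u=\sigma(u)\otimes\Pi$, and all equations hold. Only $Q_{\star,0}$ and $Q_{\star,1}$ use the same power of $\Pi$, and their supports are disjoint because $J$ has no fixed point. This proves (ii).

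For (iii), write $M\approx M'$ if $p^{-1}\|M-M'\|_\Fr^2\to0$. This relation respects sums and products of matrices with bounded operator norm. Orthogonality gives $[g;0,1][g;1,2]=[g;0,2]$. Hence $M_uM_\varnothing\approx M_\varnothing M_u$, and $M_uM_v\approx M_{uv}M_\varnothing$ whenever $uv\in\mathcal L$. The orthogonal matrices $\sigma(u):=M_uM_\varnothing\tp$ therefore satisfy $\sigma(u)\sigma(v)\approx\sigma(uv)$. It follows that every polynomial in $\mathcal P$, evaluated at $\sigma(J)$ and the $\sigma(s_{\omega,i})$, is $\approx0$. Also, $\sigma(J)\approx Q_{\star,0}\tp Q_{\star,1}$, so its normalized trace tends to zero.

We finish with a standard rounding argument. Let $R_1,\dots,R_i$ be commuting symmetric involutions, with $i\ge0$. Let $M$ be orthogonal, with $M^2\approx I$ and $MR_l\approx R_lM$ for all $l$. Average $R(M+M\tp)R/2$ over all $R$ in the group generated by the $R_l$. The result is a symmetric matrix $M'\approx M$ commuting with every $R_l$. With $\sgn0=1$, we have $|\sgn\lambda-\lambda|\le|\lambda^2-1|$. Thus $\sgn M'\approx M$ is a symmetric involution commuting with every $R_l$.

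Apply this first to $\sigma(J)$ and then, separately for each $\omega$, to $\sigma(s_{\omega,1}),\sigma(s_{\omega,2}),\dots$ in turn. For the rounded matrices, \eqref{eq:PVM} defines a strategy on a space of dimension $(\frac12+o(1))p$. Its losing probability tends to zero, so $\cM$ halts.
\end{IEEEproof}

\subsection{Construction of $F$}

Let $\rho$ be the maximal correlation of $P$, that is, the largest singular value of $f\mapsto\E[f(U)|V]$ on mean-zero functions. Our assumptions give $0<\rho<1$ \cite{Wit}. Let $m$ be its multiplicity. Choose corresponding singular functions $\phi:\mathcal U\to\R^m$ and $\psi:\mathcal V\to\R^m$ with algebraic values. They have mean zero and identity covariance, and $\E[\phi(U)\psi(V)\tp]=\rho I$. Define
\[
\xi^\pm(u,v):=\frac{\phi(u)\pm\psi(v)}{\sqrt{2(1\pm\rho)}},\qquad\xi:=(\xi^+,\xi^-)\in\R^{2m}.
\]
Then $\xi(U,V)$ has mean zero and identity covariance.

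Take $h_1,\dots,h_t$ from Lemma \ref{lem:eq}, and put
\[
\tilde h:=\sum_{e=1}^tB^eh_e,\qquad h:=\frac{\tilde h}{1+\sum_{a,b}|\tilde h(a,b)|},\qquad\Lambda:=\begin{pmatrix}I&h\\h\tp&I\end{pmatrix}.
\]
The eigenvalues of $\Lambda$ lie in $(0,2)$. Let $\delta=1/q$, $\X=\mathcal U^d$, and $\Y=\mathcal V^d$. Define $F=F_{B,q}=(F',F'')$ by
\begin{align*}
F'(x,y)&:=\delta^{1/2}(\Lambda^{1/2}\otimes I_m)\Bigl(\bigl(\xi^+(x_a,y_a)\bigr)_{a\le d},\ \bigl(\xi^-(x_a,y_a)\bigr)_{a\le d}\Bigr),\\
F''(x,y)&:=\delta^{3/4}\bigl(\mathbf 1_{(x,y)}-P^{\otimes d}\bigr)\in\R^{\X\times\Y},
\end{align*}
where $\mathbf 1_{(x,y)}$ is a coordinate vector. Then $\|F\|^2\le(2d\max\|\xi\|^2+2)\delta$. We split $Z^n=(Z',Z'')$ according to the two parts of $F$.

Let $D_1(s)$ be the divergence of the law of $\sqrt s\,\xi(U,V)+G$ from $\gamma$, where $G\sim\gamma$ is independent of $(U,V)$. Define
\[
\theta_q:=D_1(d\delta)+7md^2\delta^{5/2}.
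\]
This is computable, since $D_1$ is an explicit Gaussian integral. The density in question, relative to $\gamma$, is
\[
\E\,e^{\sqrt s\langle\xi,z\rangle-s\|\xi\|^2/2}=1+\frac s2\bigl(\|z\|^2-2m\bigr)+O\bigl(s^{3/2}e^{C\|z\|}\bigr)
\]
as $s\to0$, for a constant $C$. Under $\gamma$, the variance of $\|z\|^2$ is $4m$. The inequality $(1+x)\log(1+x)\le x+x^2/2+|x|^3$, valid for $x\ge-1$, now gives $D_1(s)\le ms^2/2+o(s^2)$. Hence
\begin{equation}
\theta_q\le\Bigl(\frac{md^2}2+o(1)\Bigr)\delta^2\qquad(q\to\infty).\label{eq:theta}
\end{equation}

At blocklength $n$, let $\Phi,\Psi,\Xi^\pm\in\R^{nm}$ collect the vectors $\phi(U_i)$, $\psi(V_i)$, and $\xi^\pm(U_i,V_i)$, respectively, and let $\Xi=(\Xi^+,\Xi^-)$. For a $d$-tuple $Q$ of $nm\times nm$ matrices, define the linear map
\[
L_Q(z^+,z^-):=(\Lambda^{1/2}\otimes I_{nm})\bigl((Q_az^+)_{a\le d},\ (Q_az^-)_{a\le d}\bigr).
\]
By construction,
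\begin{equation}
L_Q\tp L_Q=\begin{pmatrix}\sum_aQ_a\tp Q_a&h[Q]\\h[Q]\tp&\sum_aQ_a\tp Q_a\end{pmatrix}.\label{eq:frame}
\end{equation}

\subsection{Halting machines}

Suppose that $\cM$ halts, and let $Q^0_1,\dots,Q^0_d$ be the $n\times n$ permutation matrices of Lemma \ref{lem:eq}(ii). Use the code
\[
(X_{j,a},Y_{j,a})=(U_i,V_i)\quad\text{whenever }Q^0_a(j,i)=1.
\]
Each $(X_j,Y_j)$ consists of $d$ distinct source letters, so it has law $P^{\otimes d}$. Each source letter is used $d$ times.

Put $Q_a=Q^0_a\otimes I_m$. Up to the order of coordinates, the signal in $Z'$ is $\sqrt\delta\,L_Q\Xi$. By \eqref{eq:frame}, $L_Q\tp L_Q=dI$. After a rotation, $Z'$ therefore consists of the $n$ independent vectors $\sqrt{d\delta}\,\xi(U_i,V_i)+G_i'$, with $G_i'\sim\gamma$, and some independent pure noise. Consequently,
\begin{equation}
D(P_{Z'}\|\gamma)=nD_1(d\delta),\qquad I(X_j,Y_j;Z')\le md^2\delta,\label{eq:first}
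\end{equation}
and the pairs $(U_i,V_i)$ are conditionally independent given $Z'$.

Draw a second copy of the source, conditionally independent of the first given $Z'$, and let $(\tilde X^n,\tilde Y^n)$ be its encoding. Put
\[
\Omega:=\sum_j\bigl\langle F''(X_j,Y_j),F''(\tilde X_j,\tilde Y_j)\bigr\rangle.
\]
Bounding relative entropy by the R\'enyi divergence of order $2$ gives
\[
D(P_{Z''|Z'=z}\|\gamma)\le\log\E[e^\Omega|Z'=z].
\]
Given $Z'$, the variable $\Omega$ is a function of $2n$ independent source letters, each of which can change it by at most $4d\delta^{3/2}$. The bounded differences inequality \cite{McD} yields
\[
\log\E[e^\Omega|Z']\le\E[\Omega|Z']+4d^2\delta^3n.
\]
By Pinsker's inequality and \eqref{eq:first},
\[
\E\Omega=\delta^{3/2}\sum_j\E\bigl\|P_{X_jY_j|Z'}-P^{\otimes d}\bigr\|^2\le2md^2\delta^{5/2}n.
\]
The chain rule now gives $\Delta(P,F)\le D_1(d\delta)+6md^2\delta^{5/2}<\theta_q$. This proves part (a).

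\subsection{Rounding nearly linear functions}

\begin{lem}[Discrete coefficients]\label{lem:round}
For every finite set $\mathcal F\subset\R$ there are a finite set $\mathcal E\subset\R$ containing $0$ and a constant $C$, both depending only on $\mathcal F$, $P$, and $\phi$, with the following property. Let $f:\mathcal U^n\to\mathcal F$, and put
\[
c:=\E[f(U^n)\Phi],\qquad\eta:=\Var\bigl(f(U^n)-\langle c,\Phi\rangle\bigr).
\]
Then some $\tilde c\in\mathcal E^{nm}$ with at most $C$ nonzero entries satisfies $\|c-\tilde c\|^2\le C\eta$.
\end{lem}

\begin{IEEEproof}
We may assume $|\mathcal F|\ge2$. Both $\|c\|^2$ and $\eta$ are at most $\Var f$, which is bounded. If $\eta$ exceeds a fixed positive constant, we can take $\tilde c=0$. So assume that $\eta$ is small.

Write $c=(c_1,\dots,c_n)$ with $c_i\in\R^m$, and let $\mathcal D=\mathcal F-\mathcal F$. For $\mathcal I\subseteq\{1,\dots,n\}$, replace the letters $U_i$, $i\in\mathcal I$, by independent copies $U_i'$. This changes $f$ by an element of $\mathcal D$. Hence
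\begin{equation}
\E\dist(\zeta_{\mathcal I},\mathcal D)^2\le4\eta,\qquad\text{where }\zeta_{\mathcal I}:=\sum_{i\in\mathcal I}\langle c_i,\phi(U_i)-\phi(U_i')\rangle.\label{eq:resample}
\end{equation}

The vectors $\phi(u)-\phi(u')$ span $\R^m$. Choose a basis $w_1,\dots,w_m$ among them, and let $\mathcal B$ be the finite set of vectors whose inner product with each $w_l$ lies in $\mathcal D$. Taking $\mathcal I=\{i\}$ in \eqref{eq:resample} gives $\tilde c_i\in\mathcal B$ with $\|c_i-\tilde c_i\|^2\le C_1\eta$. If $\tilde c_i\ne0$, then $\|c_i\|$ is bounded away from zero. There are thus boundedly many such indices, and they contribute $O(\eta)$ to $\|c-\tilde c\|^2$.

Let $\mathcal I$ be any set of indices with $\tilde c_i=0$, and put $v=\sum_{i\in\mathcal I}\|c_i\|^2$. By independence, $\E\zeta_{\mathcal I}^2=2v$ and $\E\zeta_{\mathcal I}^4\le C_2v^2$. If $g$ is the least positive element of $\mathcal D$, then $\dist(z,\mathcal D)^2\ge z^2-4z^4/g^2$ for all $z$. So \eqref{eq:resample} gives $2v-C_3v^2\le4\eta$, and $v$ cannot lie in $(4\eta,1/C_3]$.

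Adding one index to $\mathcal I$ increases $v$ by at most $C_1\eta$. If $(4+C_1)\eta\le1/C_3$, induction on $|\mathcal I|$ shows that $v\le4\eta$ for every such $\mathcal I$. The lemma follows, with $\mathcal E$ the set of coordinates of vectors in $\mathcal B$.
\end{IEEEproof}

\subsection{Non-halting machines}

Fix $B$ as specified in Step 4 below. That choice depends only on the source and on $h_1,\dots,h_t$. Suppose that the conclusion of part (b) fails. By \eqref{eq:theta}, there is a sequence $\delta\to0$, with codes of lengths $n=n(\delta)$, such that
\begin{equation}
D(P_{Z^n}\|\gamma)\le\Bigl(\frac{md^2}2+o(1)\Bigr)\delta^2n.\label{eq:good}
\end{equation}
We show that $\cM$ halts. Below, $o(n)$ means $n$ times a quantity that vanishes along this sequence.

Since Gaussians maximize entropy, a signal with mean $\mu$ and covariance $\Sigma$, observed in standard Gaussian noise, has an output law satisfying
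\begin{equation}
D(\,\cdot\,\|\gamma)\ge\frac12\|\mu\|^2+\frac12\tr\bigl(\Sigma-\log(I+\Sigma)\bigr).\label{eq:maxent}
\end{equation}

\emph{Step 1: The code is nearly linear.} Applying \eqref{eq:maxent} to $Z''$ and using \eqref{eq:good} gives $\sum_j\|P_{X_jY_j}-P^{\otimes d}\|^2=O(\delta^{1/2}n)$. Hence
\begin{equation}
\sum_j\|P_{X_jY_j}-P^{\otimes d}\|=o(n).\label{eq:pin}
\end{equation}

The singular values for $P^{\otimes n}$ are products of those for $P$. On mean-zero functions, the largest is $\rho$, with singular functions $\Phi$ and $\Psi$. All others are at most some $\rho'<\rho$ that does not depend on $n$. For real functions of $U^n$ and $V^n$, write the orthogonal decompositions
\[
f=\E f+\langle c,\Phi\rangle+f_\perp,\qquad g=\E g+\langle c',\Psi\rangle+g_\perp.
\]
Then $\Cov(f,g)\le\rho\langle c,c'\rangle+\frac{\rho'}2(\E f_\perp^2+\E g_\perp^2)$, and so
\begin{equation}
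\rho\|c-c'\|^2+(\rho-\rho')(\E f_\perp^2+\E g_\perp^2)\le\rho(\Var f+\Var g)-2\Cov(f,g).\label{eq:gap}
\end{equation}

Take $f$ and $g$ to be corresponding coordinates of $\phi(X_{j,a})$ and $\psi(Y_{j,a})$. Their means and the right side of \eqref{eq:gap} are Lipschitz functions of $P_{X_jY_j}$ that vanish at $P^{\otimes d}$. Define
\[
\Phi_a:=(\phi(X_{j,a}))_{j\le n},\qquad\Psi_a:=(\psi(Y_{j,a}))_{j\le n},\qquad Q_a:=\E[\Phi_a\Phi\tp].
\]
Summing \eqref{eq:gap} and using \eqref{eq:pin}, we obtain
\begin{equation}
\E\|\Phi_a-Q_a\Phi\|^2+\E\|\Psi_a-Q_a\Psi\|^2=o(n).\label{eq:linear}
\end{equation}
Another use of \eqref{eq:pin} gives
\begin{equation}
\tr(Q_a\tp Q_b)=\E\langle\Phi_a,\Phi_b\rangle+o(n)=nm\,\mathbf 1\{a=b\}+o(n).\label{eq:trace}
\end{equation}

\emph{Step 2: The coefficients nearly form a tight frame.} Let $\delta\Sigma_0$ be the covariance of the signal in $Z'$. By \eqref{eq:linear}, that signal divided by $\sqrt\delta$ differs from $L_Q\Xi$ by $o(n)$ in mean square. Both have second moment $O(n)$, so the Cauchy--Schwarz inequality gives
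\begin{equation}
\|\Sigma_0-L_QL_Q\tp\|_*=o(n).\label{eq:cov}
\end{equation}

Let $\chi(\lambda)=\lambda^2$ for $0\le\lambda\le2d$, and $\chi(\lambda)=4d\lambda-4d^2$ for $\lambda>2d$. Comparing derivatives shows that
\[
\delta\lambda-\log(1+\delta\lambda)\ge\frac{\delta^2\chi(\lambda)}{2(1+2d\delta)}\qquad(\lambda\ge0).
\]
Applying \eqref{eq:maxent} to $Z'$ therefore gives $\tr\chi(\Sigma_0)\le2md^2n+o(n)$.

The $\ell_1$ distance between the ordered spectra of two symmetric matrices is at most the $\|\cdot\|_*$ distance between the matrices \cite{Bhatia}. Since $\chi$ is Lipschitz and $\chi(0)=0$, it follows from \eqref{eq:cov} that the $2nm$ eigenvalues $\lambda_i$ of $L_Q\tp L_Q$ satisfy $\sum_i\chi(\lambda_i)\le2md^2n+o(n)$. By \eqref{eq:frame} and \eqref{eq:trace}, $\sum_i\lambda_i=2mdn+o(n)$. Thus
\[
\sum_i\bigl(\chi(\lambda_i)-2d\lambda_i+d^2\bigr)\le o(n).
\]
The summand equals $(\lambda_i-d)^2$ if $\lambda_i\le2d$, and is at least $d(\lambda_i-d)$ otherwise. Hence $\sum_i|\lambda_i-d|=o(n)$. Reading off the blocks in \eqref{eq:frame} yields
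\begin{equation}
\Bigl\|\sum_aQ_a\tp Q_a-dI\Bigr\|_*=o(n),\qquad\|\tilde h[Q]\|_*=o(n).\label{eq:tight}
\end{equation}

\emph{Step 3: The coefficients can be made discrete and sparse.} Since $\|M\tp M'\|_*\le\|M\|_\Fr\|M'\|_\Fr$, the trace estimate in \eqref{eq:trace} and the bounds \eqref{eq:tight} survive any change of the $Q_a$ with squared Frobenius norm $o(n)$. We make two such changes.

First, apply Lemma \ref{lem:round} to every row of every $Q_a$, with $\mathcal F$ the set of coordinate values of $\phi$. The total squared change is $o(n)$ by \eqref{eq:linear}. All entries now lie in $\mathcal E$, and each row has boundedly many nonzero entries.

Second, let $\tau_i$ be the diagonal entries of $\sum_aQ_a\tp Q_a$. By \eqref{eq:tight}, $\sum_i|\tau_i-d|=o(n)$, and so $\sum_{i:\tau_i>2d}\tau_i=o(n)$. Set column $i$ of every $Q_a$ to zero whenever $\tau_i>2d$. Each column now has squared norm at most $2d$, and hence boundedly many nonzero entries.

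The resulting $Q_a$ have bounded operator norms. Moreover, the entries of all the $h_e[Q]$ lie in a finite set $\mathcal E'$ that depends only on the source and on $h_1,\dots,h_t$. In particular, $\mathcal E'$ does not depend on $B$.

\emph{Step 4: The equations separate.} Choose $0<u_0\le u_1$ such that all nonzero elements of $\mathcal E'$ have modulus in $[u_0,u_1]$, and take $B\ge1+2u_1/u_0$. Suppose that $z_1,\dots,z_t\in\mathcal E'$, and that $z_e$ is the last nonzero one. Then
\[
\Bigl|\sum_lB^lz_l\Bigr|\ge B^e\Bigl(u_0-\frac{u_1}{B-1}\Bigr)\ge\frac{u_0}2.
\]
Applied to each matrix entry, this gives $\|h_e[Q]\|_\Fr\le(2u_1/u_0)\|\tilde h[Q]\|_\Fr$ for all $e$.

The operator norms are bounded, so both matrices in \eqref{eq:tight} have squared Frobenius norm $o(n)$. Hence $\|h_e[Q]\|_\Fr^2=o(n)$ for all $e$. By Lemma \ref{lem:eq}(i), it follows that $\|Q_a\tp Q_a-I\|_\Fr^2=o(n)$ for each $a$.

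Finally, replace each $Q_a$ by an orthogonal factor in its polar decomposition. The change has Frobenius norm at most $\|Q_a\tp Q_a-I\|_\Fr$. In view of \eqref{eq:trace}, the new matrices satisfy the hypothesis of Lemma \ref{lem:eq}(iii), so $\cM$ halts. This proves part (b) and completes the proof of Theorem \ref{thm:synth}.

\section{Proof of Theorem \ref{thm:main}}

\subsection{From synthesis to transmission}

Assume that $C_{\rm Exact}(\pi)>I(S;T)$. By \eqref{eq:collapse}, $S$ and $T$ are dependent given $K$. Define
\[
P:=\bigotimes_\kappa\bigl(\pi_{ST|K=\kappa}\bigr)^{\otimes r_0\Pr(K=\kappa)}.
\]
One letter of $P$ consists of $r_0$ letters of the original source with prescribed values of $K$. We call it a \emph{bundle}. The maximal correlation of a product is the largest maximal correlation of its factors. Hence $P$ satisfies the hypotheses of Theorem \ref{thm:synth}. Put
\[
H_0:=r_0H(S,T|K),\qquad H_1:=r_0\min\{H(S|K),H(T|K)\},
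\]
so that $0<H_1\le H_0$.

We will build a channel component that carries the common part and almost nothing else. It relies on the following bound.

\begin{lem}[Agreement entropy]\label{lem:agree}
There is a constant $C_P$ with the following property. Let $f(U^n)$ and $g(V^n)$ be arbitrary functions, where $(U^n,V^n)\sim P^{\otimes n}$. Let $E$ equal their common value when they agree, and a special symbol otherwise. Then $H(E)\le C_P$.
\end{lem}

\begin{IEEEproof}
Since $P$ is indecomposable, there is $p\in(1,2)$ such that $\|\E[w(U^n)|V^n]\|_2\le\|w\|_p$ for all $n$ and all real functions $w$ \cite{AG}. This also follows from the general hypercontractivity theorem in \cite[Chapter~10]{OD}, because the left side is at most the $L^2$ norm of the noise operator with parameter $\rho$ applied to $w$.

Thus $p_i:=\Pr(f=g=i)\le\Pr(f=i)^{1/p}\Pr(g=i)^{1/2}$. With $\nu=(1/p+1/2)^{-1}<1$, H\"older's inequality gives $\sum_ip_i^\nu\le1$. Since $x\log(1/x)\le x^\nu/(1-\nu)$, we may take $C_P=1+1/(1-\nu)$.
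\end{IEEEproof}

\begin{lem}[Reduction]\label{lem:red}
Given a map $F$ with algebraic values and $\frac12\max\|F\|^2\le H_1$, a computable real $\theta>0$, and a rational $\epsilon\in(0,1)$, one can compute a rational MAC $\sN$ such that
\[
\Delta(P,F)<\theta\ \Longrightarrow\ R^*(\pi,\sN)\ge r_0\ \Longrightarrow\ \Delta(P,F)\le\theta+(4+C_P)\epsilon.
\]
\end{lem}

\begin{IEEEproof}
Let $\beta=H_0+\theta+2\epsilon$. The inputs are $A_1=(x,b_1,c_1)$ and $A_2=(y,b_2,c_2)$. The output has three components, which are conditionally independent given the inputs.
\begin{enumerate}
\item The component $\hat Z$ is the output of a finite rational channel with input $(x,y)$, chosen so that $|I(X,Y;\hat Z)-I(X,Y;Z)|<\epsilon$ for every input distribution. Such a channel exists: the mutual informations of successively finer quantizations of $Z$ converge uniformly by Dini's theorem, and the transition probabilities can then be perturbed to rationals. It can be found by search, because both informations are computable continuous functions on the simplex.
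\item The component $\hat B$ equals $b_1+b_2+N$ modulo $L$, where $b_1,b_2\in\mathbb Z_L$ and $\log L>\beta$. The noise $N$ has a rational law depending on $(x,y)$, chosen so that $\iota(x,y):=\log L-H(N|x,y)$ is within $\epsilon$ of $\beta-\frac12\|F(x,y)\|^2$.
\item The component $\hat C$ is erased with probability $1-\epsilon$. Otherwise it equals $c_1$ if $c_1=c_2$, and a special symbol if $c_1\ne c_2$. The inputs $c_1,c_2$ range over $L'$ values, where $\epsilon\log L'>r_0H(S,T)$.
\end{enumerate}

For any law of $(X^n,Y^n)$, replace the outputs $Z_j$ by $\hat Z_j$ one at a time, as in \cite{LS}. By the chain rule, each replacement changes the mutual information by a difference of single-letter informations conditioned on the other outputs. Each change is therefore at most $\epsilon$. Together with \eqref{eq:golden}, this gives
\begin{equation}
\Bigl|I(X^n,Y^n;\hat Z^n)+\sum_j\E\,\iota(X_j,Y_j)-n\beta+D(P_{Z^n}\|\gamma)\Bigr|\le2\epsilon n.\label{eq:account}
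\end{equation}

\emph{First implication.} Take a synthesis code of length $\ell$ with normalized divergence $\theta'<\theta$. Let $n$ be large and $k=r_0n$. Both senders know $K^k$, so they can select the same disjoint bundles from their $k$ source letters. By the law of large numbers, they obtain $n-o(n)$ bundles in expectation, and never more than $n$. They apply the synthesis code to groups of $\ell$ bundles and use a fixed $(x,y)$ in the remaining positions. A fixed position contributes at most $H_1$ to the divergence. Hence, for large $n$,
\begin{equation}
\E\,D(P_{Z^n|K^k}\|\gamma)\le n\theta'+o(n)<n\theta.\label{eq:ach}
\end{equation}

Fix such an $n$, and apply Proposition \ref{prop:CES} to $\pi^{\otimes k}$ and $\sN^{\otimes n}$. The common part of $\pi^{\otimes k}$ is $K^k$. Choose $X^n,Y^n$ as above, let $b_1^n,b_2^n$ be independent and uniform, and let $c_1^n=c_2^n=W$ be uniform. We check the four conditions.

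The component $\hat B^n$ alone contributes $\sum_j\E\,\iota(X_j,Y_j)>n(H_0-H_1)$ to the right side of each single-sender condition. Both $H(S^k|T^k)$ and $H(T^k|S^k)$ are at most $n(H_0-H_1)$, so these two conditions hold. Next, $\hat B^n$ is uniform and independent of $(\hat Z^n,K^k,W)$. Using \eqref{eq:account} conditionally on $K^k$, and then \eqref{eq:ach}, we get
\[
I(A_1^n,A_2^n;O^n|K^k,W)>n(\beta-2\epsilon-\theta)=H(S^k,T^k|K^k).
\]
Finally, $\hat C^n$ alone gives $I(A_1^n,A_2^n;O^n)\ge n\epsilon\log L'>H(S^k,T^k)$. Thus rate $r_0$ is achievable.

\emph{Second implication.} Suppose that $R^*(\pi,\sN)\ge r_0$. Source letters can be removed from a code by fixing them to their best values. So there are $(k,n)$ codes with vanishing error, $k\le r_0n$, and $k/n\to r_0$. Fano's inequality gives
\begin{equation}
nH_0\le I(A_1^n,A_2^n;O^n|K^k)+o(n).\label{eq:fano}
\end{equation}

Condition on $K^k$. Let $n'\ge n$ be the least integer such that the $k$ source letters can be completed to $n'$ bundles by adding independent letters. The law of large numbers gives $\E n'=n+o(n)$. Append $n'-n$ fixed inputs to $(X^n,Y^n)$. The result is a synthesis code of length $n'$ for $P$, so
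\[
D(P_{Z^n|K^k}\|\gamma)\ge n\Delta(P,F)-(n'-n)H_1.
\]

Since the three output components are conditionally independent given the inputs, their joint information is at most the sum of their separate informations. Given $K^k$, the component $\hat B^n$ carries at most $\sum_j\E[\iota(X_j,Y_j)|K^k]$. The component $\hat C^n$ carries at most $n\epsilon C_P$, by Lemma \ref{lem:agree} applied at each time. Now \eqref{eq:account} and \eqref{eq:fano} yield
\[
H_0\le\beta+2\epsilon-\Delta(P,F)+\epsilon C_P,
\]
which is the claimed bound.
\end{IEEEproof}

\subsection{The uncomputable case}

Given $\cM$, compute $q_0\ge2$ with $c_{\cM}/q_0\le2H_1$. For $B\ge2$ and $q\ge q_0$, let $\sN_{B,q}$ be the MAC of Lemma \ref{lem:red} for $F_{B,q}$, $\theta_q$, and $\epsilon=q^{-3}$.

If $\cM$ halts, then $R^*(\pi,\sN_{B,q})\ge r_0$ for all such $B$ and $q$, by Theorem \ref{thm:synth}(a). If $\cM$ does not halt, then Theorem \ref{thm:synth}(b) provides $B$ and $q\ge q_0$ with $\Delta(P,F_{B,q})>\theta_q+(4+C_P)q^{-3}$. For this pair, $R^*(\pi,\sN_{B,q})<r_0$. Thus
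\[
\cM\text{ does not halt}\quad\Longleftrightarrow\quad R^*(\pi,\sN_{B,q})<r_0\ \text{ for some }B\ge2,\ q\ge q_0.
\]
The non-halting machines are not recursively enumerable, so neither are the rational MACs with $R^*(\pi,\sN)<r_0$.

One use of $\sN^{\otimes\ell}$ is the same as $\ell$ uses of $\sN$, so $R^*(\pi,\sN^{\otimes\ell})=\ell R^*(\pi,\sN)$. An algorithm with additive error $c$ would therefore approximate $R^*(\pi,\sN)$ within $c/\ell$ for every $\ell$. We could then enumerate the channels with $R^*(\pi,\sN)<r_0$, a contradiction. This proves part (b).

\subsection{The computable case}

For completeness, we recall the standard argument for part (a). By \eqref{eq:collapse}, we have $S-K-T$. The senders compress $K^k$ into a common message. They compress $S^k$ and $T^k$, conditionally on $K^k$, into private messages. The coding theorem of \cite{SW} then achieves \eqref{eq:SW}.

Conversely, $A_{1,j}$ and $A_{2,j}$ are independent given $K^k$ in any code. Fano's inequality and memorylessness give
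\[
kH(S|K)=H(S^k|T^k)\le\sum_jI(A_{1,j};O_j|A_{2,j},K^k)+o(k),
\]
and symmetrically for $T$. In the same way,
\begin{align*}
kH(S,T|K)&\le\sum_jI(A_{1,j},A_{2,j};O_j|K^k)+o(k),\\
kH(S,T)&\le\sum_jI(A_{1,j},A_{2,j};O_j)+o(k).
\end{align*}
Let $W$ consist of $K^k$ and an independent uniform time index. The support lemma reduces its alphabet to size $|\mathcal A_1||\mathcal A_2|+2$ while preserving $P_{A_1A_2}$ and the three conditional informations. Compactness then gives \eqref{eq:SW}. The resulting rate is the maximum of a computable continuous function on a product of simplices, and so it is computable. This completes the proof of Theorem \ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{GK}
P.~G\'acs and J.~K\"orner. Common information is far less than mutual information. {\em Problems of Control and Information Theory}, 2(2):149--162, 1973.

\bibitem{Wit}
H.~S. Witsenhausen. On sequences of pairs of dependent random variables. {\em SIAM Journal on Applied Mathematics}, 28(1):100--113, 1975.

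\bibitem{Wyner}
A.~D. Wyner. The common information of two dependent random variables. {\em IEEE Transactions on Information Theory}, 21(2):163--179, 1975.

\bibitem{KLE}
G.~R. Kumar, C.~T. Li, and A.~El~Gamal. Exact common information. In {\em IEEE International Symposium on Information Theory}, pages 161--165, 2014.

\bibitem{YuTan}
L.~Yu and V.~Y.~F. Tan. On exact and $\infty$-R\'enyi common informations. {\em IEEE Transactions on Information Theory}, 66(6):3366--3406, 2020.

\bibitem{Yu}
L.~Yu. Exact common information and exact channel synthesis for correlated discrete sources. arXiv:2609.24120, 2026.

\bibitem{AK}
R.~Ahlswede and J.~K\"orner. On common information and related characteristics of correlated information sources. In {\em General Theory of Information Transfer and Combinatorics}, pages 664--677. Springer, 2006.

\bibitem{SW}
D.~Slepian and J.~K. Wolf. A coding theorem for multiple access channels with correlated sources. {\em Bell System Technical Journal}, 52(7):1037--1076, 1973.

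\bibitem{CES}
T.~M. Cover, A.~El~Gamal, and M.~Salehi. Multiple access channels with arbitrarily correlated sources. {\em IEEE Transactions on Information Theory}, 26(6):648--657, 1980.

\bibitem{Dueck}
G.~Dueck. A note on the multiple access channel with correlated sources. {\em IEEE Transactions on Information Theory}, 27(2):232--235, 1981.

\bibitem{Pad}
A.~Padakandla. Communicating correlated sources over MAC and interference channels II: Joint source-channel coding. {\em IEEE Transactions on Information Theory}, 67(6), 2021.

\bibitem{KU}
W.~Kang and S.~Ulukus. A new data processing inequality and its applications in distributed source and channel coding. {\em IEEE Transactions on Information Theory}, 57(1):56--69, 2011.

\bibitem{LW}
A.~Lapidoth and M.~Wigger. A necessary condition for the transmissibility of correlated sources over a MAC. In {\em IEEE International Symposium on Information Theory}, 2016.

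\bibitem{Korner}
J.~K\"orner. The concept of single-letterization in information theory. In {\em Open Problems in Communication and Computation}. Springer, 1987.

\bibitem{EP}
D.~Elkouss and D.~P\'erez-Garc\'ia. Memory effects can make the transmission capability of a communication channel uncomputable. {\em Nature Communications}, 9:1149, 2018.

\bibitem{Agarwal}
M.~Agarwal. Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels. arXiv:1804.05977, 2018.

\bibitem{Li}
C.~T. Li. Undecidability of network coding, conditional information inequalities, and conditional independence implication. arXiv:2205.11461, 2022.

\bibitem{LALS}
F.~Leditzky, M.~A. Alhejji, J.~Levin, and G.~Smith. Playing games with multiple access channels. {\em Nature Communications}, 11:1497, 2020.

\bibitem{BMZ}
A.~Bhattacharyya, A.~Mehta, and Y.~Zhao. On the undecidability of quantum channel capacities. arXiv:2601.22471, 2026.

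\bibitem{GKS}
B.~Ghazi, P.~Kamath, and M.~Sudan. Decidability of non-interactive simulation of joint distributions. In {\em IEEE Symposium on Foundations of Computer Science}, 2016.

\bibitem{DMN}
A.~De, E.~Mossel, and J.~Neeman. Non interactive simulation of correlated distributions is decidable. In {\em ACM-SIAM Symposium on Discrete Algorithms}, 2018.

\bibitem{Steinberg}
Y.~Steinberg. Resolvability theory for the multiple-access channel. {\em IEEE Transactions on Information Theory}, 44(2):472--487, 1998.

\bibitem{BCV}
L.~Bowen, M.~Chapman, and T.~Vidick. The Aldous--Lyons conjecture II: Undecidability. arXiv:2501.00173.

\bibitem{MIP}
Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen. $\mathsf{MIP}^*=\mathsf{RE}$. arXiv:2001.04383, 2020.

\bibitem{BCLV}
L.~Bowen, M.~Chapman, A.~Lubotzky, and T.~Vidick. The Aldous--Lyons conjecture I: Subgroup tests. arXiv:2408.00110, 2024.

\bibitem{RM}
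M.~Rupf and J.~L. Massey. Optimum sequence multisets for synchronous code-division multiple-access channels. {\em IEEE Transactions on Information Theory}, 40(4):1261--1266, 1994.

\bibitem{FKN}
E.~Friedgut, G.~Kalai, and A.~Naor. Boolean functions whose Fourier transform is concentrated on the first two levels. {\em Advances in Applied Mathematics}, 29(3):427--437, 2002.

\bibitem{McD}
C.~McDiarmid. On the method of bounded differences. In {\em Surveys in Combinatorics}, pages 148--188. Cambridge University Press, 1989.

\bibitem{Bhatia}
R.~Bhatia. {\em Matrix Analysis}. Springer, 1997.

\bibitem{AG}
R.~Ahlswede and P.~G\'acs. Spreading of sets in product spaces and hypercontraction of the Markov operator. {\em Annals of Probability}, 4(6):925--939, 1976.

\bibitem{OD}
R.~O'Donnell. {\em Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{LS}
D.~Leung and G.~Smith. Continuity of quantum channel capacities. {\em Communications in Mathematical Physics}, 292:201--215, 2009.

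\end{thebibliography}

\end{document}
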